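# Beyond Yamamoto's bound for regulators of real quadratic fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1971 Yamamoto constructed infinitely many real quadratic fields whose regulator is $\gg(\log D)^3$, where $D$ is the field discriminant. We raise the exponent from $3$ to $7/2-o(1)$, unconditionally.

## 1. Introduction

Let $K$ be a real quadratic field with discriminant $D$, fundamental unit $\varepsilon>1$, regulator $R=\log\varepsilon$ and class number $h_K$. Gauss's conjecture that $h_K=1$ infinitely often would imply that $R=D^{1/2+o(1)}$ infinitely often. Large regulators are easy to produce in non-maximal orders. For fields, the known results are much weaker.

* Yamamoto [11] proved that $R\gg(\log D)^3$ for infinitely many fields. Reiter [10] gave an effective version of his criterion.
* Halter-Koch [6] claimed the exponent $4$, but the proof is invalid; see Jacobson–Williams [7, p. 634] and Patterson [9]. Bernardini [1] repaired the underlying criterion in 2025, but found no family attaining the exponent $4$.
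* Diao [4] proved in 2026 that the fundamental solution of Pell's equation has logarithm $\gg(\log D)^{3/2}(\log\log D)^{-1/2}$ for almost all $D$.

To my knowledge, Yamamoto's bound has remained the record, and it has been open whether $R/(\log D)^3$ is unbounded. We prove that it is, by a power of $\log D$.

**Theorem 1.** *There is an absolute constant $c>0$ such that infinitely many real quadratic fields satisfy*
$$R\ \ge\ c\,\frac{(\log D)^{7/2}}{(\log\log D)^{20}}.$$

**Corollary 2.** *Infinitely many real quadratic fields satisfy*
$$h_K\ll \frac{\sqrt D\,(\log\log D)^{20}}{(\log D)^{5/2}}.$$
*For infinitely many squarefree $d$, the period of the continued fraction of $\sqrt d$ has length $\gg(\log d)^{5/2}(\log\log d)^{-20}$.*

*Proof.* For the first claim use $2h_KR=\sqrt D\,L(1,\chi_D)\ll\sqrt D\log D$. For the second, the product of the complete quotients over a period is a unit greater than $1$, and each of them is less than $2\sqrt d$. ∎

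The best previous class number bound I know of is $h_K\ll\sqrt D(\log D)^{-2}(\log\log D)^{-1}$, which Bernardini [1] proved for a denser family of fields. Theorem 1 does not reach the exponent $4$, and I have not optimised the power of $\log\log D$.

### Method

The starting point is Patterson's thesis [9], which classifies certain families with *small* regulator, of order $(\log D)^2$. There, two ways of writing a discriminant as a square plus a simple remainder give two principal ideals, which are then composed. Extra multipliers may be inserted without disturbing this composition, provided they ramify.

We use this freedom in the opposite direction. Our fields are generated by the square roots of
$$(\alpha p x^n+x-1)^2+4\alpha p x^n,\qquad x=pq,\quad \alpha\mid x-1. \tag{1}$$
The case $\alpha=1$ is a family of Yamamoto's type, and $\alpha$ plays the role of Patterson's multiplier $r$. We arrange that $x-1$ has very many divisors $\alpha$. This gives many fields in which the same two relations hold.

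If all these fields had small regulators, an auxiliary polynomial would force their fundamental units to depend algebraically on $\alpha$ (Section 4). They would then come from a unit of a function field, and this is impossible (Section 5).

The auxiliary polynomial is in the spirit of the gcd theorem of Bugeaud, Corvaja and Zannier [3]. It gains a factor of about $(\log D)^{1/2}$, as Diao's determinant argument [4] does over the trivial bound $R\gg\log D$. We need no upper bound for the square factors of (1).

### Conventions

Throughout, $n$ is a sufficiently large integer. Implied constants are absolute. If a hypothesis contains $n^{O(1)}$, the constants in the conclusion may depend on that exponent.

An integer polynomial in a bounded number of variables is *moderate* if its degree is $n^{O(1)}$ and its coefficients are at most $\exp(n^{O(1)})$ in absolute value. Sums, products, compositions and resultants of moderate polynomials are moderate. So are the factors over $\mathbb Z$ of a nonzero moderate polynomial, by Gelfond's inequality [2, §1.6].

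Besides textbook facts, we use two results.

**Linnik's theorem.** For $m\ge2$ there is a prime $p\equiv1\pmod m$ with $p\le m^{O(1)}$.

**Effective Hilbert irreducibility** (Paredes–Sasyk [8, Theorem 1.2]). Let $\Phi\in\mathbb Z[X,Y]$ be irreducible, with partial degrees $d_X,d_Y\ge1$ and coefficients bounded by $H$. The number of integers $|t|\le B$ for which $\Phi(t,Y)$ has an integer root is
$$\ll d_Y^{12}d_X^{5}(1+\log H)^6B^{1/d_Y}.$$

## 2. A random multiplier

We construct a random integer $\alpha$ that always divides a fixed number of size $\exp(O((\log n)^8))$, but behaves generically in two respects. Put
$$B=\exp\big((\log n)^2\big),\qquad E=\exp\big(2(\log B)^2\big).$$

Let $\mathcal B$ be the set of positive integers up to $B$ with no prime factor above $(\log B)^3$. Counting products of $t=\lfloor\log B/(3\log\log B)\rfloor$ such primes gives
$$|\mathcal B|\ge\big(\tfrac12(\log B)^2\big)^t\ge B^{3/5}.$$
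Also $\log\operatorname{lcm}(\mathcal B)\le(\log B)^4=(\log n)^8$.

For $d\ge1$ define a homomorphism $\pi_d:\mathbb Q^\times\to(\mathbb Z/d\mathbb Z)^\times$ by requiring
$$\pi_d(a)\equiv a\,\ell^{-v_\ell(a)}\pmod{\ell^j}$$
for each prime power $\ell^j$ exactly dividing $d$. The next lemma follows the random subset-product method of Erdős and Rényi [5].

**Lemma 3.** *Let $m=\lceil100\log E\rceil$. There are positive integers $g_1,\dots,g_m\le E^{40}$ with the following property. Let $\gamma=\prod g_i^{e_i}$, where the $e_i$ are independent and uniform in $\{0,1\}$. Then for all $d\le E^{10}$ and $a\in(\mathbb Z/d\mathbb Z)^\times$,*
$$\frac1{2\varphi(d)}\le\Pr(\pi_d(\gamma)=a)\le\frac2{\varphi(d)}. \tag{2}$$

*Proof.* Let $g$ be a uniform random integer in $[1,E^{40}]$, and let $d\le E^{10}$. Consider the event that $v_\ell(g)\le2$ for all primes $\ell\mid d$. This event, and the value of $\pi_d(g)$ on it, depend only on $g\bmod d^3$. For a uniform residue modulo $d^3$, the event has probability at least $1/\zeta(3)>4/5$, and conditionally on it $\pi_d(g)$ is uniform.

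For a nontrivial character $\chi$ of $(\mathbb Z/d\mathbb Z)^\times$, the mean of $|1+\chi|/2$ over the group is at most $1/\sqrt2$, by Cauchy–Schwarz. Hence
$$\mathbb E\,\frac{|1+\chi(\pi_d(g))|}2\le\frac15+\frac4{5\sqrt2}+O(E^{-10})<\frac45.$$
For independent copies $g_1,\dots,g_m$ of $g$, the expectation of
$$\sum_{d\le E^{10}}\ \sum_{\chi\ne1}\ \prod_{i=1}^m\frac{|1+\chi(\pi_d(g_i))|}2$$
is therefore at most $E^{20}(4/5)^m<1/2$. Fix $g_i$ for which the sum is below $1/2$. Fourier inversion gives (2). ∎

Let $\beta$ be uniform in $\mathcal B$ and independent of $\gamma$, and put
$$\alpha=\beta\gamma,\qquad Q=\operatorname{lcm}(\mathcal B)\,g_1\cdots g_m.$$
Then $\alpha\mid Q$ and $\log Q\ll(\log n)^8$. The bounds (2) also hold with $\alpha$ in place of $\gamma$. Taking for $d$ a power of $2$ in $(E^{10}/2,E^{10}]$ shows that
$$\text{each value of $\alpha$ has probability at most }8E^{-10}. \tag{3}$$

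Call a set of values of $\alpha$ *dense* if its probability is at least $n^{-O(1)}$, and *negligible* if its probability is at most $n^{O(1)}B^{-1/10}$. A union of $n^{O(1)}$ negligible sets, with a common implied exponent, is negligible. Since $B$ grows faster than every power of $n$, a dense set is not negligible.

**Lemma 4.** *Let $\Phi\in\mathbb Z[X,Y]$ be moderate and irreducible, with $\deg_Y\Phi\ge2$. The set of $\alpha$ for which $\Phi(\alpha,Y)$ has an integer root is negligible.*

*Proof.* If $\deg_X\Phi=0$, the set is empty. Otherwise fix $\gamma$ and apply effective Hilbert irreducibility to the primitive part of $\Phi(\gamma X,Y)$. This leaves at most $n^{O(1)}B^{1/2}$ values of $\beta$, out of at least $B^{3/5}$. ∎

**Lemma 5.** *Let $W\in\mathbb Z[X]$ have degree $n^{O(1)}$ and a nonzero complex root $\rho$. Let $L$ be a set of $n^{O(1)}$ primes. The set of $\alpha$ for which $W(\alpha)$ is nonzero and has all its prime factors in $L$ is negligible.*

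*Proof.* By Gauss's lemma we may assume that $W$ is the primitive minimal polynomial of $\rho$, of degree $k$. Consider only $\alpha$ in the set in question.

For each place $v$ of $\mathbb Q$, let $\rho_{v,1},\dots,\rho_{v,k}$ be the roots of $W$ in $\overline{\mathbb Q}_v$, and put
$$\lambda_{v,i}(\alpha)=\log\frac{\max(|\alpha|_v,|\rho_{v,i}|_v)}{|\alpha-\rho_{v,i}|_v}.$$
Write $h$ for the absolute logarithmic Weil height. The product formula gives
$$k\,h(\alpha/\rho)=\sum_{i=1}^k\sum_v\lambda_{v,i}(\alpha). \tag{4}$$
For a prime $\ell$ we have $\lambda_{\ell,i}\ge0$. For $j\ge1$, the ultrametric inequality also gives
$$\lambda_{\ell,i}(\alpha_1),\ \lambda_{\ell,i}(\alpha_2)>(j-1)\log\ell\quad\Longrightarrow\quad\alpha_1/\alpha_2\in1+\ell^j\mathbb Z_\ell. \tag{5}$$
We bound the terms of (4) in four groups.

*Primes $\ell\notin L$.* By Gauss's lemma,
$$1=|W(\alpha)|_\ell=\prod_i\frac{|\alpha-\rho_{\ell,i}|_\ell}{\max(1,|\rho_{\ell,i}|_\ell)}.$$
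Each factor is at most $1$, so each equals $1$. Thus $\lambda_{\ell,i}(\alpha)=0$.

*Primes $\ell\in L$ with $\ell>B$.* For fixed $\gamma,\ell,i$, (5) shows that at most one $\beta$ has $\lambda_{\ell,i}(\beta\gamma)>0$. So all these terms vanish outside a set of probability at most $k|L|/|\mathcal B|$.

*The infinite place.* If $\lambda_{\infty,i}(\beta\gamma)>\log4B$, then
$$|\beta\gamma-\rho_{\infty,i}|<\frac{\beta\gamma}{4B-1}<\frac\gamma2.$$
For fixed $\gamma$ and $i$ this determines $\beta$. So $\lambda_{\infty,i}\le\log4B$ for all $i$, outside a set of probability at most $k/|\mathcal B|$.

*Primes $\ell\le B$.* Fix $i$, and suppose that $\sum_{\ell\le B}\lambda_{\ell,i}(\alpha)>\log E$. Then the integer
$$I(\alpha)=\prod_{\ell\le B}\ell^{\lceil\lambda_{\ell,i}(\alpha)/\log\ell\rceil}$$
has a divisor $d\in(E,EB]$. For a given $d$, the condition $d\mid I(\alpha)$ determines $\pi_d(\alpha)$, by (5). It therefore has probability at most $2/\varphi(d)$.

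We sum over $d$ by Rankin's trick, with $\eta=1/\log B$. Since $\ell^\eta\le e$ for $\ell\le B$, the total probability is at most
$$2E^{-\eta}\prod_{\ell\le B}\Big(1+\sum_{j\ge1}\frac{\ell^{j\eta}}{\varphi(\ell^j)}\Big)=2B^{-2}\prod_{\ell\le B}\big(1+O(1/\ell)\big)\le B^{-1}.$$

Combining the four groups, (4) gives $h(\alpha/\rho)\le\log(4BE)$ outside a negligible set. The ratio of two values of $\alpha$ satisfying this bound has height at most $2\log(4BE)$. So there are at most $(4BE)^4\le E^5$ such values, and by (3) they too form a negligible set. ∎

## 3. The fields

Let $r$ be the least odd prime not dividing $Q$. Then $r\le n$, since $\log Q\ll(\log n)^8$. By Linnik's theorem, choose primes $p\equiv1\pmod{r^2Q}$ and $q\equiv1\pmod{pr^2Q}$ with $\log(pq)\ll(\log n)^8$. Put
$$x=pq,\qquad\Lambda=n\log x.$$
Then
$$x>Q^2>B,\qquad\log x\ll(\log n)^8. \tag{6}$$
In particular, $x$ exceeds every fixed power of $n$.

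For each $\alpha$ put $A=\alpha px^n$, and let $z>z'$ be the roots of
$$Z^2-(A+x+1)Z+x. \tag{7}$$
The discriminant of (7) is
$$(A+x+1)^2-4x=(A+x-1)^2+4A.$$
It lies strictly between $(A+x-1)^2$ and $(A+x+1)^2$ and has the same parity as they do, so it is not a square.

Let $K=\mathbb Q(z)$, with discriminant $D$, fundamental unit $\varepsilon$ and regulator $R$. These objects depend on $\alpha$, and we add a subscript when needed. A prime ($'$) denotes conjugation in $K$. The two basic relations are
$$zz'=x,\qquad(1-z)(1-z')=-A. \tag{8}$$
Since $\alpha<q$, we have
$$x^n<z<x^{n+1},\qquad x^{-n}<z'<x^{1-n},\qquad\log D\le3\Lambda. \tag{9}$$

Modulo $p$ and modulo $q$, the polynomial (7) is $Z(Z-1)$. So $p$ and $q$ split in $K$. Let $\mathfrak p,\mathfrak q$ be the primes above them that contain $z-1$. By (8),
$$v_{\mathfrak p}(1-z)=n+1,\qquad v_{\mathfrak q}(1-z)=n,\qquad v_{\mathfrak p}(z')=v_{\mathfrak q}(z')=1,$$
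while $z$ and $1-z'$ are units at $\mathfrak p$ and $\mathfrak q$. Since $z'-x=z'(1-z)$,
$$z\equiv1,\qquad z'\equiv x\pmod{\mathfrak p^n\mathfrak q^n}. \tag{10}$$

Define three elements of norm $1$:
$$w=\frac z{z'},\qquad y=w^n\,\frac{1-z}{1-z'},\qquad u=\varepsilon^4.$$
The trace of $(1-z)/(1-z')$ is $-2-(A+x-1)^2/A$. This lies in $\mathbb Z[1/x]$ because $\alpha\mid x-1$. Hence **$w$ and $y$ are units at every prime not above $p$ or $q$**. Their remaining valuations are determined by
$$(v_{\mathfrak p},v_{\mathfrak q})(w)=(-1,-1),\qquad(v_{\mathfrak p},v_{\mathfrak q})(y)=(1,0). \tag{11}$$
From (9) we get
$$\Lambda\le\log w\le(2n+1)\log x,\qquad n\Lambda\le\log|y|\le(n+2)\log w. \tag{12}$$
Finally, $z^2-x=z(z-z')$ and $u-1=\varepsilon^2(\varepsilon^2-\varepsilon'^2)$, so
$$z^2-x,\ \ u-1\ \in\ \sqrt D\,\mathcal O_K. \tag{13}$$

Let $\Delta$ be the product of the primes that divide $D$ but not $\alpha$. Then
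$$\gcd(\Delta,xA)=1,\qquad D\le4\alpha\Delta\le x\Delta. \tag{14}$$

Let $\mathcal A_0$ be the set of $\alpha$ with $\alpha\equiv r-4\pmod{r^2}$. It is dense, by (2). For $\alpha\in\mathcal A_0$, the discriminant of (7) is congruent to $A(A+4)\equiv-4r\pmod{r^2}$. Hence $r\mid\Delta$, and so $\log\Delta>1$.

**Theorem 6.** *For every sufficiently large $n$, some $\alpha\in\mathcal A_0$ satisfies*
$$R>10^{-5}\,\frac{n^{3/2}(\log\Delta)^2}{\log x}. \tag{15}$$

*Deduction of Theorem 1.* Choose such a field for each $n$. By (6) and (15), $R\to\infty$. So there are infinitely many fields, and $D\to\infty$.

If $\log D<2\log x$, then (6) and (15) give $R>(\log D)^{7/2}$ for large $n$. Otherwise (14) gives $\log\Delta\ge\frac12\log D$, and
$$R\gg\frac{\Lambda^{3/2}(\log D)^2}{(\log x)^{5/2}}\gg\frac{\Lambda^{3/2}}{(\log\Lambda)^{20}}(\log D)^2\gg\frac{(\log D)^{7/2}}{(\log\log D)^{20}}.$$
The last step uses $\log D\le3\Lambda$ and the fact that $t^{3/2}(\log t)^{-20}$ is eventually increasing. ∎

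Theorem 6 follows at once from Propositions 7 and 8 below, because a dense set is not negligible.

## 4. Small regulators force an algebraic relation

**Proposition 7.** *Suppose that (15) fails for every $\alpha\in\mathcal A_0$. Then there is a nonzero moderate $G\in\mathbb Z[Z,U]$ such that $G(z_\alpha,u_\alpha)=0$ for a dense set of $\alpha$.*

*Proof.*

**Step 1. Parameters.** On $\mathcal A_0$, the numbers $\log\Delta$, $\log u$, $\log w$ and $\log|y|$ lie in $[0,n^{O(1)}]$. By the pigeonhole principle there is a dense set $\mathcal A_1\subset\mathcal A_0$ on which:

* the integer $\delta=\lfloor\log\Delta\rfloor$ is constant;
* each of $\log u$, $\log w$ and $\log|y|$ varies by at most $n^{-5}$.

On $\mathcal A_1$ we have
$$1\le\delta\le3\Lambda,\qquad R\le4\cdot10^{-5}\,\frac{n^{3/2}\delta^2}{\log x}. \tag{16}$$
Put
$$\mu=n^2,\qquad M=\Big\lfloor\frac{\delta\mu}{20\log x}\Big\rfloor,\qquad N=\Big\lceil\frac{2n\mu^2}M\Big\rceil.$$
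For large $n$,
$$4n\le M\le n^3,\qquad20M\le\frac{\delta\mu}{\log x}\le21M,\qquad2n\mu^2\le NM\le3n\mu^2. \tag{17}$$

**Step 2. Reducing the powers of $u$.** Fix one $\alpha_0\in\mathcal A_1$. Using the values of $u,y,w$ at $\alpha_0$, define for $0\le k<N$
$$a_k=\Big\lfloor\frac{k\log u}{\log|y|}\Big\rfloor,\qquad b_k=\Big\lfloor\frac{k\log u-a_k\log|y|}{\log w}\Big\rfloor,\qquad j_k=\Big\lfloor\frac{a_k}n\Big\rfloor.$$
By (12), $0\le b_k\le n+2$. By (12), (16) and (17),
$$0\le j_k\le\frac{4NR}{n^2\Lambda}\le\frac{48\cdot10^{-5}}{M\sqrt n}\Big(\frac{\delta\mu}{\log x}\Big)^2\le\frac M{\sqrt n}. \tag{18}$$
In particular, $k,a_k,b_k\le3n^4$.

For every $\alpha\in\mathcal A_1$ put
$$\theta_k=u^ky^{-a_k}w^{-b_k},$$
using these same exponents. At $\alpha_0$ we have $0\le\log|\theta_k|<\log w$. Changing $\alpha$ within $\mathcal A_1$ changes $\log|\theta_k|$ by at most $9/n$. Since $\theta_k'=\theta_k^{-1}$, it follows from (11) and (12) that throughout $\mathcal A_1$
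$$|\theta_k|,\,|\theta_k'|\le x^{3n},\qquad v_{\mathfrak p}(\theta_k)=b_k-a_k,\qquad v_{\mathfrak q}(\theta_k)=b_k. \tag{19}$$

**Step 3. The auxiliary function.** The elements $w$ and $y$ are the values at $z$ of the rational functions
$$\mathbf w(Z)=\frac{Z^2}x,\qquad\mathbf y(Z)=\mathbf w(Z)^n\,\frac{Z(1-Z)}{Z-x},$$
which do not depend on $\alpha$. Consider
$$F(Z,U)=\sum_{k=0}^{N-1}P_k(Z)\,U^k\,\mathbf y(Z)^{-a_k}\mathbf w(Z)^{-b_k},\qquad P_k(Z)=\sum_{i=0}^{2M-1}c_{k,i}Z^i.$$
We claim that there are integers $c_{k,i}$, not all zero, with the following three properties.

**(a)** $|c_{k,i}|\le H_i:=x^{2M+n\min(i,\,2M-i)}$.

**(b)** For every $k$, the following congruences hold in $\mathbb Z[T]$:
$$P_k(1+p^nT)\equiv0\pmod{p^{n(M+j_k)}},\qquad P_k(x+p^nT)\equiv0\pmod{p^{n(M-j_k)}},$$
$$P_k(1+q^nT)\equiv P_k(x+q^nT)\equiv0\pmod{q^{nM}}.$$

**(c)** $F$ vanishes to order at least $\mu$ at $(Z,U)=(\sqrt x,1)$.

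We apply the pigeonhole principle to the integer vectors with $0\le c_{k,i}\le H_i$. Since $\sum_{i=0}^{2M-1}\min(i,2M-i)=M^2$, their number exceeds
$$x^{(n+4)NM^2}. \tag{20}$$

*Counting the residues in (b).* For an integer $a$ and a prime $\ell$, the coefficient of $T^i$ in $P_k(a+\ell^nT)$ is a multiple of $\ell^{ni}$. So this polynomial has at most $\ell^{nt(t+1)/2}$ possible residues modulo $\ell^{nt}$. For a fixed $k$, the four residues in (b) therefore take at most
$$p^{n(M^2+M+j_k^2)}\,q^{n(M^2+M)}\le x^{(n+2)M^2}$$
values. Here we used $n\le M$, and $nj_k^2\le M^2$ from (18). Over all $k$, the number of possibilities is at most
$$x^{(n+2)NM^2}. \tag{21}$$

*Counting the Taylor coefficients in (c).* Let $s=\pm\sqrt x$, and substitute $Z=s+s(s-1)\sigma$ and $U=1+\tau$. Then
$$\mathbf w=(1+(s-1)\sigma)^2,\qquad\frac{Z(1-Z)}{Z-x}=\frac{(1+(s-1)\sigma)(1+s\sigma)}{1-\sigma}.$$
Both series lie in $1+\sigma\mathbb Z[s][[\sigma]]$. So every Taylor coefficient of $F$ in $(\sigma,\tau)$ has the form $e+fs$. Here $e$ and $f$ are integer linear forms in the $c_{k,i}$, independent of the sign of $s$.

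On the polydisc $|\sigma|,|\tau|\le1/x$, we have $|Z|\le x$, and each of $U$, $1+(s-1)\sigma$, $1+s\sigma$ and $1-\sigma$ is $1+O(x^{-1/2})$. All exponents are $n^{O(1)}$, so (6) gives $|U^k\mathbf y^{-a_k}\mathbf w^{-b_k}|\le2$. Hence $|F|\le4NMx^{(n+4)M}$ on the polydisc.

Apply Cauchy's estimate for both signs of $s$, noting that $\mu\le nM/4$. For the coefficients of total order less than $\mu$, it gives
$$|e|,\,|f|\le4NM\,x^{(n+4)M+\mu}\le x^{3nM/2}.$$
There are $\mu(\mu+1)\le2\mu^2$ such integers $e,f$, each taking at most $x^{2nM}$ values. By (17), the number of possibilities for all of them is at most
$$x^{4nM\mu^2}\le x^{2NM^2}. \tag{22}$$

By (20), there are more vectors than the product of the bounds (21) and (22). So two distinct vectors give the same residues and the same Taylor coefficients of order less than $\mu$. Their difference satisfies (a), (b) and (c). This proves the claim.

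Put $\nu=\max_k\big((2n+1)a_k+2b_k\big)$ and
$$G(Z,U)=\big(Z(1-Z)\big)^\nu F(Z,U).$$
This is a moderate polynomial in $\mathbb Z[Z,U]$. It is nonzero because some $P_k$ is nonzero.

**Step 4. Divisibility of the norm.** Fix $\alpha\in\mathcal A_1$ and put
$$\xi=F(z,u)=\sum_kP_k(z)\theta_k.$$
This element is integral away from $p$ and $q$, so $\xi\xi'\in\mathbb Z[1/x]$. By (10), (19) and (b),
$$\begin{aligned}
v_{\mathfrak p}(P_k(z)\theta_k)&\ge n(M+j_k)+b_k-a_k\ge nM-n,\\
v_{\mathfrak p}(P_k(z')\theta_k')&\ge n(M-j_k)+a_k-b_k\ge nM-n-2,\\
v_{\mathfrak q}(P_k(z)\theta_k)&\ge nM,\\
v_{\mathfrak q}(P_k(z')\theta_k')&\ge nM-n-2.
\end{aligned}$$
Thus $\xi\xi'$ is an integer divisible by $x^{(2n-3)M}$.

Next expand
$$G=\sum_{i,j}(e_{ij}+f_{ij}Z)(Z^2-x)^i(U-1)^j,\qquad e_{ij},f_{ij}\in\mathbb Z.$$
The functions $Z^2-x$ and $U-1$ are local coordinates at $(\sqrt x,1)$. Also $e_{ij}+f_{ij}\sqrt x$ vanishes only if $e_{ij}=f_{ij}=0$. So (c) implies that only terms with $i+j\ge\mu$ occur.

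By (13), $G(z,u)\in(\sqrt D)^\mu\mathcal O_K$. Taking norms and using (8), we find that $D^\mu$ divides $(xA)^\nu\xi\xi'$. By (14), $\Delta^\mu$ divides $\xi\xi'$, and $\Delta$ is coprime to $x$. If $\xi\ne0$, then (17) gives
$$|\xi\xi'|\ge x^{(2n-3)M}\exp(\delta\mu)\ge x^{(2n+17)M}. \tag{23}$$

**Step 5. Size of the norm.** By (9) and (a), for $0\le i<2M$,
$$|c_{k,i}z^i|\le x^{2M+n(2M-i)+(n+1)i}\le x^{(2n+4)M},$$
$$|c_{k,i}z'^{\,i}|\le x^{2M+ni+(1-n)i}\le x^{4M}.$$
Together with (19), this gives
$$|\xi\xi'|\le(2NM)^2\,x^{6n}\,x^{(2n+8)M}\le x^{(2n+15)M}.$$
This contradicts (23) unless $\xi=0$. Hence $G(z_\alpha,u_\alpha)=0$ for every $\alpha\in\mathcal A_1$. ∎

## 5. There is no such relation

**Proposition 8.** *Let $G\in\mathbb Z[Z,U]$ be nonzero and moderate. The set of $\alpha$ with $G(z_\alpha,u_\alpha)=0$ is negligible.*

*Proof.*

**Step 1. Reduction to a rational function.** Let $Z_1,Z_2$ be the roots of
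$$Z^2-(px^nX+x+1)Z+x$$
over $\mathbb Q(X)$. At $X=\alpha$ they specialise to $z$ and $z'$.

For $j\in\{0,1\}$, let $V_1,V_2$ be the roots of $V^2-YV+x^j$ over $\mathbb Q(Y)$. Put
$$G_j(Z,V)=Z^{j\deg_UG}\,G(Z,V/Z^j),\qquad\Phi_j(X,Y)=\prod_{a,b\in\{1,2\}}G_j(Z_a,V_b).$$
As an iterated resultant, $\Phi_j$ is a moderate polynomial in $\mathbb Z[X,Y]$. It is nonzero because $Z_a$ and $V_b$ are algebraically independent over $\mathbb Q$.

Let $T_j=\operatorname{Tr}(z^ju)\in\mathbb Z$. Since $z^ju$ has norm $x^j$, the equation $G(z,u)=0$ implies
$$\Phi_0(\alpha,T_0)=\Phi_1(\alpha,T_1)=0.$$

Each $\Phi_j$ has $n^{O(1)}$ nonconstant irreducible factors, all moderate. Those independent of $Y$ vanish at $n^{O(1)}$ values of $\alpha$, which form a negligible set by (3). Those of degree at least $2$ in $Y$ contribute a negligible set, by Lemma 4.

The remaining factors have the form $g_j(X)Y-f_j(X)$, with $f_j$ and $g_j$ coprime. If such a factor vanishes at $(\alpha,T_j)$, then $g_j(\alpha)\ne0$. There are $n^{O(1)}$ ways to choose one such factor for each $j$. It therefore suffices to fix a choice and show that
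$$\mathcal S=\{\alpha:\ T_j=f_j(\alpha)/g_j(\alpha)\text{ for }j=0,1\}$$
is negligible. Assume that $\mathcal S$ is nonempty.

We have the identities
$$u=\frac{zT_1-xT_0}{z^2-x},\qquad\alpha=\frac{(z-1)(z-x)}{px^nz}.$$
Substitute, clear denominators and cancel common factors. We obtain nonzero moderate polynomials $f,g\in\mathbb Z[Z]$, coprime in $\mathbb Q[Z]$ and independent of $\alpha$, such that
$$g(z_\alpha)\ne0,\qquad u_\alpha=\frac{f(z_\alpha)}{g(z_\alpha)}\qquad(\alpha\in\mathcal S). \tag{24}$$

**Step 2. The polynomial $fg$ has a root outside $\{0,1,x\}$.** Suppose not, and take $\alpha\in\mathcal S$. Since $z-x=z(1-z')$, equation (24) gives
$$u=\kappa\,z^a(1-z)^b(1-z')^c$$
with $\kappa\in\mathbb Q^\times$ and $a,b,c\in\mathbb Z$. Dividing by the conjugate equation, we get
$$u^2=\frac u{u'}=w^a\Big(\frac{1-z}{1-z'}\Big)^{b-c}=w^{\,a-n(b-c)}\,y^{\,b-c}.$$
The left side is a unit, so (11) forces both exponents on the right to vanish. Then $u^2=1$, which is false.

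**Step 3. Conclusion.** Let $\omega\notin\{0,1,x\}$ be a root of $fg$, and put
$$W(X)=(fg)(Z_1)\,(fg)(Z_2)\in\mathbb Z[X].$$
This polynomial has degree $n^{O(1)}$, and it has the nonzero root $(\omega-1)(\omega-x)/(px^n\omega)$.

The resultant $J=\operatorname{Res}(f,g)$ is a nonzero integer with $\log|J|\le n^{O(1)}$, and it lies in the ideal $(f,g)$ of $\mathbb Z[Z]$. Let $\alpha\in\mathcal S$. Since $u$ is a unit, (24) shows that $f(z)$ and $g(z)$ generate the same ideal of $\mathcal O_K$. That ideal contains $J$. Hence
$$W(\alpha)=\operatorname{Norm}_{K/\mathbb Q}\big(f(z)g(z)\big)$$
is a nonzero divisor of $J^4$. As $J$ has $n^{O(1)}$ prime factors, Lemma 5 shows that $\mathcal S$ is negligible. ∎

This completes the proof of Theorem 6, and hence of Theorem 1.
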